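\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\Gal}{Gal}

\title{Roth's theorem for algebraic patterns in finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Roth theorem for all algebraic patterns of Cauchy--Schwarz complexity one over finite fields of large characteristic. The pattern may have any number of points, these may lie on a variety of any dimension, and no group structure is assumed. The main ingredient is an inverse theorem with polynomial bounds: the only obstructions to uniformity are characters of commutative algebraic groups composed with algebraic functions. We also determine which of these patterns satisfy the random asymptotic formula. This extends the theorem of Hong and Lim to rational function progressions of length $2m+1$ in $m$ variables.
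\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\subsection{Introduction}
Which configurations must appear in every dense set? In the integers, three term arithmetic progressions do by Roth's theorem \cite{Roth}, longer ones do by Szemer\'edi's theorem \cite{Sz}, and Bergelson and Leibman \cite{BL} added all progressions
\begin{equation}\label{eq:poly}
x,\ x+P_1(y),\ \dots,\ x+P_k(y)
\end{equation}
in which the $P_i$ are integer polynomials vanishing at $0$.

Over a finite field one can often count the configurations. Bourgain and Chang \cite{BC} did so with a power saving for $x,x+y,x+y^2$ and for $x,x+y,x+1/y$. Peluse \cite{Pel3} and Dong, Li and Sawin \cite{DLS} treated \eqref{eq:poly} for two linearly independent polynomials, and Peluse \cite{Pel} for any number of them. Hong and Lim \cite{HL} then answered a question from \cite{BC} on rational functions. They showed that if $F,G\in\mathbb{Q}(y)$ and $1,F,G$ are linearly independent, then
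\begin{equation}\label{eq:HL}
\E_{x,y\in\mathbb{F}_p}f_0(x)f_1(x+F(y))f_2(x+G(y))=\prod_{i=0}^2\E f_i+O_{F,G}\Bigl(p^{-1/10}\prod_{i=0}^2\|f_i\|_2\Bigr),
\end{equation}
poles being omitted. Later work gives better exponents in special cases \cite{KW,Lew} and analogues for corners \cite{Lim,LSTW}.

These patterns are all translation invariant, and the proofs start from Fourier expansion or from differencing. Less is known when no group is given. Following Bukh and Tsimerman \cite{BT}, Tao \cite{Tao} studied the triples $x,y,P(x,y)$ and proved that a polynomial $P$ expands large subsets of $\Fq$, in large characteristic, unless it is built from addition or multiplication. D\v{z}amonja and Toma\v{s}i\'c \cite[Section 7]{DT} have a more general dichotomy between expansion and an algebraic constraint, and they solve the constraint in dimension one. For finite sets of complex points in general position, the corresponding theory is that of Elekes and Szab\'o \cite{ES} and Bays and Breuillard \cite{BB}. These results suggest three questions about an arbitrary algebraic pattern over $\Fq$.
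\begin{enumerate}
\item Does every dense set contain the pattern?
\item Which functions take over the role of the additive characters?
\item When does a formula such as \eqref{eq:HL} hold?
\end{enumerate}

We address all three for patterns of complexity one, in every dimension. Varieties are quasi-projective and geometrically integral. A \emph{pattern} is a variety $V$ with dominant morphisms $\pi_i:V\to X_i$ for $0\le i\le k$. Over $\Fq$ its counting operator is
\[
\Lambda(f_0,\dots,f_k)=\E_{v\in V(\Fq)}\prod_{i=0}^k f_i(\pi_i(v)).
\]
For a set $I$ of indices put $\pi_I=(\pi_j)_{j\in I}$. We call $\pi_i$ \emph{independent} of $\pi_I$ if $(\pi_i,\pi_I)(V)$ is dense in $X_i\times\overline{\pi_I(V)}$. The pattern has \emph{complexity one at $i$} if the other indices can be split into two sets $I,J$ such that $\pi_i$ is independent of $\pi_I$ and also of $\pi_J$. It has \emph{complexity one} if this holds for every $i$. For linear forms this is Cauchy--Schwarz complexity at most one in the sense of Green and Tao \cite{GT}. For three points it only asks that the three maps be pairwise independent.

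A collection of varieties, morphisms and group laws has \emph{size at most $M$} if it can be written down with at most $M$ polynomials of degree at most $M$ in at most $M$ variables. Our main theorem says that a pattern of complexity one occurs in every dense set as soon as it includes the constant configurations.

\begin{thm}\label{main}
For all $M,\delta>0$ there is $c>0$ with the following property. Let $\Fq$ have characteristic at least $1/c$, and let $\pi_0,\dots,\pi_k:V\to X$ be a pattern of complexity one over $\Fq$. Suppose there is a rational map $s$ from $X$ to the smooth locus of $V$ with $\pi_i\circ s=\mathrm{id}$ for all $i$, and that these data have size at most $M$. Then every $B\subset X(\Fq)$ with $|B|\ge\delta|X(\Fq)|$ satisfies
\[
\#\{v\in V(\Fq):\pi_0(v),\dots,\pi_k(v)\in B\}\ge c\,|V(\Fq)|.
\]
\end{thm}

\begin{rem}
Let $\mu:X\times X\dashrightarrow X$ be any rational map that is dominant in each variable, is defined at a general point of the diagonal, and satisfies $\mu(x,x)=x$. Then dense sets contain a positive proportion of the triples $x,y,\mu(x,y)$. Roth's theorem is the case $\mu=(x+y)/2$. One may equally take $\mu=(x+y)^{-1}(x^2+y^2)$ on $n\times n$ matrices.
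\end{rem}

\begin{rem}
Smoothness cannot be omitted. Let $\epsilon$ be a nonsquare and let $V$ be the surface $z^2=\epsilon xy(x-y)^2$, with $\pi_0=x$ and $\pi_1=y$. The set of nonzero squares contains only the configurations with $x=y$.
\end{rem}

Theorem \ref{main} comes from our answer to question (2). A \emph{cover} is a dominant morphism of varieties with finite fibers. A \emph{phase} on $X$ is a function
\begin{equation}\label{eq:phase}
\phi(x)=\sum_{y\in Y(\Fq),\ y\mapsto x}\chi(\alpha(y)),
\end{equation}
where $Y\to X$ is a cover, $\alpha:Y\to A$ is a morphism to a connected commutative algebraic group, and $\chi$ is a character of $A(\Fq)$. Its size is that of the geometric data. There is no restriction on $\chi$.

\begin{thm}\label{inverse}
For every $d$ there is $N=N(d)$, and for every $M$ there is $C=C(d,M)$, with the following property. Let $\Fq$ have characteristic at least $C$. Consider a pattern over $\Fq$ of size at most $M$, with $\dim V\le d$, that has complexity one at $0$. If $f_0,\dots,f_k$ are $1$-bounded and
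\[
|\Lambda(f_0,\dots,f_k)|\ge\delta\ge Cq^{-1/N},
\]
then $|\E_{x\in X_0(\Fq)}f_0(x)\phi(x)|\ge\delta^N/C$ for some phase $\phi$ of size at most $C$ with $\dim A\le d$.
\end{thm}

The exponent does not depend on the degrees of the maps. This carries over to our answer to question (3).

\begin{thm}\label{criterion}
For a pattern of complexity one over $\mathbb{Q}$, consider the following conditions over $\mathbb{C}$.
\begin{enumerate}
\item[(a)] If $R_i\in\mathbb{C}(X_i)$ and $\sum_iR_i\circ\pi_i=0$, then every $R_i$ is constant.
\item[(b)] For all finite extensions $L_i/\mathbb{C}(X_i)$, the tensor product over $\mathbb{C}(V)$ of the algebras $L_i\otimes_{\mathbb{C}(X_i)}\mathbb{C}(V)$ is a field.
\end{enumerate}
If both hold, then for all $\Fq$ of large enough characteristic and all $1$-bounded $f_i$,
\[
\Lambda(f_0,\dots,f_k)=\prod_{i=0}^k\E f_i+O(q^{-c}),
\]
where $c>0$ depends only on $k$ and $\dim V$. If either fails, then the formula fails, even with error $o(1)$, along a sequence of finite fields whose characteristics tend to infinity.
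\end{thm}

\begin{cor}\label{prog}
Let $F_0=0$ and $F_1,\dots,F_k\in\mathbb{Q}(y_1,\dots,y_m)^D$. Suppose that the maps $x+F_i(y)$ form a pattern of complexity one, and that $1$ and the $kD$ coordinates of $F_1,\dots,F_k$ are linearly independent. Then, for $\Fq$ of large enough characteristic and $1$-bounded $f_i:\Fq^D\to\mathbb{C}$,
\[
\E_{x\in\Fq^D,\,y\in\Fq^m}\prod_{i=0}^kf_i(x+F_i(y))=\prod_{i=0}^k\E f_i+O(q^{-c}),
\]
where poles are omitted and $c=c(k,m,D)>0$.
\end{cor}

For $D=1$ and $k=2m$, complexity one holds if the $m$ differences $F_{i_j}-F_{i_0}$ are algebraically independent for all distinct $i_0,\dots,i_m$. An example is the five term progression $x,x+y,x+z,x+yz,x+y/z$. For $m=1$ the condition is automatic, and we recover \eqref{eq:HL} for bounded functions with a weaker exponent.

In dimension one a ternary relation either is a group law in disguise or is not. The difficulty in higher dimension is that a group may govern only a quotient of the pattern, may appear only after several uses of the Cauchy--Schwarz inequality, and need not be commutative. Moreover, Theorem \ref{main} needs a description of the obstructions when a group is present, so a dichotomy would not suffice.

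There are two new steps. The first is an induction in the spirit of the algebraic geometry PET induction of \cite{HL}, in which the quantity that decreases is a transcendence degree. Each Cauchy--Schwarz step either lowers it or produces a group configuration. The second step handles the resulting group $G$. The average then runs over an unknown finite cover of $G^2$, and we show that only the part of this cover coming from the three coordinates $g,h,gh$ matters.

We do not treat small characteristic, and the constants $c$ in Theorem \ref{main} and $C$ in Theorem \ref{inverse} are not effective. Nor do we treat higher complexity. In particular, rational function progressions in one variable with four or more terms are outside the scope of this paper.

Section \ref{sec:convention} fixes the notation. Section \ref{sec:PET} contains the induction, and Section \ref{sec:group} the estimates for groups on which it ends. The results above are deduced in Section \ref{sec:final}.

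\subsection{Acknowledgments}
Several ideas are borrowed. The use of ultraproducts, Cauchy--Schwarz and fundamental groups for such problems is from Tao \cite{Tao}; see also \cite{PStar}. The group configuration theorem is due to Zilber and Hrushovski. To our knowledge Hrushovski first suggested applying it to Tao's problem; compare \cite[Theorem 7.3]{DT}. The representation theoretic bound is that of Gowers \cite{Gow}, and related results for definable sets are in \cite{PSto}. Replacing a function by a dual function comes from degree lowering \cite{Pel,PP}. Comparing the singularities of translates of a cover follows \cite{FKM}. The deduction of Theorem \ref{main} is modeled on Furstenberg's proof of Roth's theorem \cite{Fur}.

\section{Convention}\label{sec:convention}

\subsection{Notation}
Fix finite fields $\mathbb{F}_{q_n}$ whose characteristics tend to infinity, and a nonprincipal ultrafilter on $\mathbb{N}$. Let $\bF$ be the ultraproduct and $\bK$ its algebraic closure. Then $\Gal(\bK/\bF)=\widehat{\mathbb{Z}}$ is generated by Frobenius, and we fix an isomorphism of fields $\bK\cong\mathbb{C}$. A variety, morphism or algebraic group over $\bF$ is the same as a sequence of such objects of bounded size over the $\mathbb{F}_{q_n}$. Dimension, dominance and smoothness pass in both directions.

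A \emph{function} on a variety $W$ over $\bF$ means a sequence of functions on the sets $W(\mathbb{F}_{q_n})$, bounded uniformly in $n$. Characters and phases are also sequences. We suppress $n$ and write $\E_W$ for the average over $W(\Fq)$. All statements hold for almost all $n$ in the sense of the ultrafilter, with implied constants independent of $n$.

Fix an integer $d$ and a sequence $0<\delta\le1$ with $\delta q^{1/N}\to\infty$, where $N$ is sufficiently large in terms of $d$. A quantity is \emph{large} if its modulus is $\gg\delta^{O_d(1)}$. The exponent here depends on $d$ alone, and an error $O(q^{-1/O_d(1)})$ does not affect largeness. A function $f$ on $X$ is \emph{structured} if $\E_Xf\phi$ is large for some phase with $\dim A\le d$. Equivalently, $\E_Yf\,\chi(\alpha)$ is large for data as in \eqref{eq:phase}. If the pullback of $f$ to a cover is structured, then so is $f$.

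\subsection{Fourier Analysis Notation}
For a function $F$ on a finite group and an irreducible unitary representation $\rho$, put $\widehat F(\rho)=\E_gF(g)\rho(g)$. With $L^2$-norms taken for the uniform probability measure, Plancherel's identity gives
\begin{equation}\label{eq:fourier}
|\E_{g,h}F_1(g)F_2(h)F_3(gh)|\le\|F_1\|_2\|F_2\|_2\max_\rho\|\widehat{F_3}(\rho)\|_{\mathrm{op}},
\qquad
\|\widehat F(\rho)\|_{\mathrm{op}}\le\frac{\|F\|_2}{\sqrt{\dim\rho}}.
\end{equation}

\subsection{Algebraic Geometry Terminology}
A \emph{variable} on $W$ is a finite tuple $a$ from $\bF(W)$. Its \emph{locus} is the closure of its image in affine space, and $f(a)$ denotes a function on the locus evaluated at $a$. We write $\acl(a)$ for the algebraic closure of $\bK(a)$ inside a fixed algebraic closure of $\bK(W)$. We write $\dim(a/b)$ for the transcendence degree of $\bK(a,b)$ over $\bK(b)$, and $\dim a$ when $b$ is empty. We call $a,b$ \emph{independent over $e$} if $\dim(a/b,e)=\dim(a/e)$. The same terms apply to tuples from the algebraic closure of $\bK(W)$.

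A variable $a$ is \emph{saturated} if $\bF(a)$ is algebraically closed in $\bF(W)$. This means that its generic fiber is geometrically irreducible. Any variable can be saturated by appending entries algebraic over it, which replaces its locus by a cover.

We use the Lang--Weil bound \cite{LW} in the following ways without comment. We have $|W(\Fq)|=(1+O(q^{-1/2}))q^{\dim W}$. Proper closed subsets, and components that are not geometrically irreducible, contribute $O(q^{-1})$ to averages, so varieties may be shrunk freely. A saturated variable $a$ is uniformly distributed on its locus $X$ up to $O(q^{-1/2})$ in total variation. If moreover $W'\to X$ is dominant, then after shrinking $W\times_XW'$ is a variety whose two factors are independent over $a$. Up to the same error, a uniform point of it is obtained by choosing $w'$ uniformly and then $w$ uniformly in the corresponding fiber.

Let $G$ be a connected algebraic group over $\mathbb{C}$, with derived group $G'$. We recall three facts.
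\begin{enumerate}
\item[(G1)] The group $\pi_1(G)$ is finitely generated and abelian. A connected finite \'etale cover of $G$ with a chosen point above the identity is an isogeny in a unique way.
\item[(G2)] For a finite abelian group $Z$, each class in $H^2(G,Z)$ vanishes on some isogenous cover. Indeed $\pi_2$ of a Lie group is trivial, so $H^2(G,Z)=H^2(\pi_1(G),Z)$, and this dies on a subgroup of finite index.
\item[(G3)] If $\pi_1(G)$ is torsion free, then $G'$ is simply connected. Indeed $\pi_1(G')$ injects into $\pi_1(G)$ because $\pi_2(G/G')=0$. It is finite because $G'$ is the derived group of a connected linear group \cite{Ros}.
\end{enumerate}

\section{Algebraic Geometry PET Induction}\label{sec:PET}

This section proves the following form of the inverse theorem. The case of a group is postponed to Theorem \ref{group}, whose proof uses only Lemma \ref{cover} from this section.

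\begin{thm}\label{PET}
Let $a,b,c$ be variables on $W$ of dimension at most $d$, with $a$ independent of $b$ and also of $c$. If $\E_Wf(a)g(b)h(c)$ is large, then $f$ is structured.
\end{thm}

We first record two operations that preserve a large average.

\begin{lem}[Covering]\label{cover}
Let $L$ be a finite extension of $\bK(W)$ that is Galois over $\bF(W)$. There are finitely many covers $W_\sigma\to W$ with $\bK(W_\sigma)=L$ such that, for every function $\Phi$ on $W$,
\[
\E_W\Phi=\E_\sigma\E_{W_\sigma}\Phi+O(q^{-1/2}).
\]
Every field between $\bK$ and $L$ that is stable under $\Gal(L/\bF(W))$ equals $\bK(e)$ for a variable $e$ on $W_\sigma$.
\end{lem}

\begin{proof}
Let $\sigma$ run over the $[L:\bK(W)]$ lifts of Frobenius to $\Gal(L/\bF(W))$. The closed subgroup generated by $\sigma$ maps isomorphically onto $\widehat{\mathbb{Z}}$. Its fixed field is therefore the function field of a cover $W_\sigma$ with $\bK(W_\sigma)=L$. After shrinking $W$, these are the twists of one finite \'etale geometrically Galois cover. Each geometric point above a point of $W(\Fq)$ is rational for exactly one twist, which gives the formula. The last statement is Galois descent.
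\end{proof}

\begin{lem}[Slicing]\label{slice}
Let $u$ be a variable on $W$, let $\Phi$ be a function on $W$, and let finitely many tuples from $\bK(W)$ be given. There is a subvariety $W'\subset W$ over $\bF$ with $|\E_{W'}\Phi|\ge|\E_W\Phi|-O(q^{-1/2})$ on which each given tuple $a$ is defined and has dimension $\dim(a/u)$.
\end{lem}

\begin{proof}
Saturate $u$. Over a dense open subset of its locus, the fibers are varieties on which the given tuples have the stated dimensions. Up to $O(q^{-1/2})$, the average $\E_W\Phi$ is the mean of the averages over these fibers. Choose the best one.
\end{proof}

We call this \emph{fixing $u$}. It does not change the locus of a variable independent of $u$.

\begin{lem}\label{two}
Let $a,b$ be independent variables on $W$, and let $\alpha:W\to A$ be a morphism to a connected commutative group of dimension at most $d$. If $\E_Wf(a)g(b)\chi(\alpha)$ is large, then $f$ is structured.
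\end{lem}

\begin{proof}
Extend a transcendence basis of $\bF(b)$ to a transcendence basis $u$ of $\bF(W)$ over $\bF(a)$, and fix $u$. After shrinking, the slice is a cover of the locus of $a$ on which $b$ is constant.
\end{proof}

Next we show that alternating between the fibers of two variables forgets everything except their common part. Given $b,c$, the field $\acl(b)\cap\acl(c)$ is Galois stable. By Lemma \ref{cover} we can pass to a cover, keeping a given average large, on which this field is $\acl(e)$ for a variable $e$. We then saturate $b$ and $c$, so that the entries of $e$ lie in both $\bF(b)$ and $\bF(c)$. Put $t=\dim b+1$. Let $W_t$ be the iterated fiber product consisting of chains $(w_1,\dots,w_{2t})$ with
\[
c(w_1)=c(w_2),\quad b(w_2)=b(w_3),\quad\dots,\quad c(w_{2t-1})=c(w_{2t}).
\]
Write $b_-=b(w_1)$ and $b_+=b(w_{2t})$. The variable $e$ is the same at all $w_j$.

\begin{lem}\label{chain}
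The variables $b_-,b_+$ are independent over $e$. If $\dim b=O_d(1)$ and $\E_W\Phi\,g(b)h(c)$ is large, then so is
\begin{equation}\label{eq:chain}
\E_{W_t}\,g(b_-)\overline{g(b_+)}\prod_{j=1}^t\Phi(w_{2j-1})\overline{\Phi(w_{2j})}.
\end{equation}
\end{lem}

\begin{proof}
Let $P_b,P_c$ be the conditional expectations on $L^2(W(\Fq))$ given $b$ and given $c$. Put $T=P_c\Phi P_b$. Then $\|Tg\|_2$ is large. Hence so is $\langle(T^*T)^tg,g\rangle$, by the spectral theorem and Jensen's inequality. This equals \eqref{eq:chain} up to $O(q^{-1/2})$.

Put $z_0=b(w_1)$, $z_1=c(w_1)$, $z_2=b(w_2)$, $z_3=c(w_3)$, and so on up to $z_{2t}=b_+$. Since $w_{j+1}$ is independent of $w_1,\dots,w_j$ over $z_j$,
\[
\dim(z_0/z_j)=\dim(z_0/z_j,z_{j+1})\le\dim(z_0/z_{j+1}).
\]
These integers lie between $0$ and $\dim b$, so equality holds for some $j<2t$. The smallest variety over $\acl(z_j,z_{j+1})$ containing $z_0$ is then defined over both $\acl(z_j)$ and $\acl(z_{j+1})$. Its minimal field of definition lies in their intersection, which is $\acl(e)$. Thus
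\[
\dim(z_0/e)=\dim(z_0/z_j)\le\dim(z_0/z_{2t})\le\dim(z_0/e),
\]
which proves the independence.
\end{proof}

The induction will stop at a group. We use the group configuration theorem in the form of \cite[Theorem 3.1]{BB}. Place six tuples at the six points of a complete quadrilateral. Suppose that on each of the four lines every tuple is algebraic over the other two, and that all other triples are independent, everything being over $\bK$. Then the three tuples on a chosen line are interalgebraic with generic points $g,h,hg$ of a connected algebraic group over $\bK$.

\begin{prop}\label{config}
Let $x,y,z$ be pairwise independent variables on $W$, with $y$ saturated, and put $r=\dim z$. Let $(x_1,z_1),(x_2,z_2)$ be the copies of $(x,z)$ on the fiber square of $W$ over $y$. Let $e$ be a transcendence basis over $\bK$ of $\acl(x_1,x_2)\cap\acl(z_1,z_2)$. Then $x_1,x_2,e$ are pairwise independent and $\dim e\le r$.

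If $\dim e=r$, there are a connected algebraic group $G$ of dimension $r$ over $\bK$ and generic points $\gamma_1\in G(\acl(x))$, $\gamma_2\in G(\acl(y))$ with $\acl(\gamma_1\gamma_2)=\acl(z)$.
\end{prop}

\begin{proof}
Work with three copies $(x_i,z_i)$, independent over $y$. Each of $x_i,z_i$ is independent of $y$, and hence independent of $y$ together with the other two copies. It follows that the $x_i$ are independent and the $z_i$ are independent. It also follows that each $x_i$ is independent of $(z_1,z_2,z_3)$ and each $z_i$ is independent of $(x_1,x_2,x_3)$. So $e$ is independent of each of $x_1,x_2,z_1,z_2$. Since $\dim(e,z_1)\le\dim(z_1,z_2)=2r$, we get $\dim e\le r$.

Suppose $\dim e=r$, and define $e_{ij}$ in the same way from copies $i$ and $j$. The tuples $z_i,z_j,e_{ij}$ are pairwise independent of total dimension $2r$, so each is algebraic over the other two. Hence $\dim(z_1,e_{12},e_{13})=3r$, and by symmetry the $e_{ij}$ are pairwise independent. The triple $(e_{12},e_{13},e_{23})$ is independent of $z_1$ and lies in $\acl(z_1,z_2,z_3)$, so it has dimension $2r$. This gives the four lines. Any other triple generates all six points along lines, so it has dimension $3r$ and is independent.

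We obtain $G$ and generic points $g_1=hg_2$ with $\acl(g_i)=\acl(z_i)$ and $\acl(h)=\acl(e_{12})$. Now $z_2$ is algebraic over $(x_2,x_1,z_1)$, and it is independent of $(x_1,z_1)$ over $(x_2,y)$. So $z_2$ is algebraic over $(x_2,y)$. Therefore the coordinates of $h$ and of $g_2$ are roots of monic polynomials over $\bK(x_1,x_2)$ and $\bK(y,x_2)$ respectively.

Consider the values of $x_2$ at which these polynomials are defined and have roots giving points $h,g_2\in G$ with product $g_1$. They form a constructible subset of the locus of $x_2$, defined over $\acl(x_1,y,z_1)$. It contains the generic point, because $x_2$ is independent of $(x_1,y,z_1)$. So it contains a $\bK$-point. There we get $g_1=\gamma_1\gamma_2$ with $\gamma_1$ algebraic over $x_1$ and $\gamma_2$ algebraic over $y$. Both are generic, since $g_1$ is generic over $y$ and also over $x_1$.
\end{proof}

\begin{prop}\label{pairwise}
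Let $x,y,z$ be pairwise independent variables on $W$ with $\dim x=O_d(1)$ and $\dim z\le d$. If $\E_Wf(x)g(y)h(z)$ is large, then $f$ is structured.
\end{prop}

\begin{proof}
We induct on $r=\dim z$. The case $r=0$ is Lemma \ref{two}. Let $r>0$, saturate $y$, and take $e$ as in Proposition \ref{config}.

Suppose first that $\dim e<r$. By the Cauchy--Schwarz inequality in $y$, the function
\[
f(x_1)\overline{f(x_2)}\cdot h(z_1)\overline{h(z_2)}
\]
has a large average on the fiber square. Apply Lemma \ref{chain} with $b=(x_1,x_2)$, $c=(z_1,z_2)$ and $\Phi=1$. We get a large average of $f(x_1)\overline{f(x_2)}h'(b_+)$ for some function $h'$, where $(x_1,x_2)$ is independent of $b_+$ over $e$. Let $u$ be a transcendence basis of $\bF(b_+)$ over $\bF(e)$. It is independent of $(x_1,x_2)$. After fixing $u$, the variable $b_+$ is interalgebraic with $e$, and $x_1,x_2,e$ keep their joint locus. The induction hypothesis now applies to $x_1,x_2,b_+$.

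Suppose now that $\dim e=r$, and take $G,\gamma_1,\gamma_2$ from Proposition \ref{config}. Pass to a cover on which $\gamma_1,\gamma_2\in G(\bK(W))$, and saturate $z$. Define the dual function
\[
\mathcal{D}(z)=\E\bigl(f(x)g(y)\mid z\bigr).
\]
By the Cauchy--Schwarz inequality, $\E_Wf(x)g(y)\overline{\mathcal{D}(z)}$ is large. Let $u$ consist of three parts: a transcendence basis of $x$ over $\gamma_1$ chosen among the entries of $x$, one of $y$ over $\gamma_2$ chosen likewise, and one of $\bF(W)$ over $\bF(x,y)$. Then $u$ is independent of $(\gamma_1,\gamma_2)$, and hence of $z$.

Fix $u$. The slice has dimension $2r$, and on it $x,y,z$ are interalgebraic with $\gamma_1,\gamma_2,\gamma_1\gamma_2$. By Theorem \ref{group}, the function $\overline{\mathcal{D}}$, and hence $\mathcal{D}$, is structured on the locus $X$ of $z$. So $\E_Y\mathcal{D}\,\chi(\alpha)$ is large for some cover $Y\to X$ and some $\alpha,\chi$. Returning to the unsliced $W$, this says that $f(x)g(y)\chi(\alpha)$ has a large average on $W\times_XY$. Lemma \ref{two} shows that $f$ is structured.

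There are at most $d$ inductive steps, so all exponents are bounded in terms of $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PET}]
Apply Lemma \ref{chain} with $\Phi=f(a)$, and put $a_j=a(w_j)$ and $x=(a_1,\dots,a_{2t})$. In the notation of that proof, $a_{j+1}$ is independent of $z_j$ by hypothesis, and hence of $w_1,\dots,w_j$. So $b_-,a_1,\dots,a_{2t}$ are independent. Reversing the chain gives the same for $b_+$.

After we fix $e$, the variables $x,b_-,b_+$ are therefore pairwise independent, and the locus of $x$ is the $2t$-th power of the locus of $a$. By Proposition \ref{pairwise}, the function $\prod_jf(a_{2j-1})\overline{f(a_{2j})}$ is structured. Apply Lemma \ref{two} on the corresponding cover, with the variables $a_1$ and $(a_2,\dots,a_{2t})$.
\end{proof}

\section{Estimates on Algebraic Groups}\label{sec:group}

We now prove the estimate that was assumed in Section \ref{sec:PET}. The proof has three parts. We first arrange that the group is defined over $\bF$, and that the three variables account for as much of the cover $W\to G^2$ as possible. We then remove the rest of the cover by a box norm estimate. What remains is a convolution on $G(\Fq)$, to which only characters contribute.

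\begin{thm}\label{group}
Let $G$ be a connected algebraic group over $\bK$ of dimension $r$, where $1\le r\le d$. Let $W$ have dimension $2r$, and let $x_1,x_2,x_3$ be variables on it. Suppose that $\acl(x_i)=\acl(\gamma_i)$, where $\gamma_1,\gamma_2$ are independent generic points of $G$ and $\gamma_3=\gamma_1\gamma_2$. If $\E_Wf_1(x_1)f_2(x_2)f_3(x_3)$ is large, then $f_3$ is structured.
\end{thm}

We need two geometric statements. Both are over $\bK$, and $G$ is any connected algebraic group.

\begin{lem}\label{stein}
Let $\beta_1:W_1\to G$ and $\beta_2:W_2\to G$ be dominant. Embed $\bK(G)$ in $\bK(W_1\times W_2)$ by the map $\beta_1\beta_2$. Then its relative algebraic closure is the function field of an isogenous cover of $G$.
\end{lem}

\begin{proof}
Let $Z$ be the normalization of $G$ in this relative algebraic closure, and define $Z_1$ in the same way from $\beta_1$. For general $w_2$, the rational map $W_1\times\{w_2\}\dashrightarrow Z$ is dominant and factors through $Z_1$. So the branch locus of $Z\to G$ lies in the right translate by $\beta_2(w_2)$ of the branch locus of $Z_1\to G$. These translates have no common point. Thus $Z\to G$ is \'etale, and (G1) applies.
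\end{proof}

Let $p_1,p_2,p_3:G^2\to G$ send $(g,h)$ to $g,h,gh$. Let $\cM$ be the compositum of the algebraic closures of the three fields $p_i^*\bK(G)$. It is a Galois extension of $\bK(G^2)$. Define
\[
\kappa:G^3\to G^2,\qquad\kappa(u_1,u_2,u_3)=(u_2^{-1}u_3,\ u_3^{-1}u_1),
\]
so that $p_i\circ\kappa$ does not involve $u_i$. Give $G^6$ the coordinates $u_i^0,u_i^1$, and for $\omega\in\{0,1\}^3$ put $\kappa_\omega=\kappa(u_1^{\omega_1},u_2^{\omega_2},u_3^{\omega_3})$.

\begin{prop}\label{monodromy}
Let $L/\bK(G^2)$ be a finite Galois extension. Let $\Omega$ be the compositum over $\bK(G^6)$ of the pullbacks $\kappa_\omega^*L$ with $\omega\ne0$. Embed $\bK(G^2)$ in $\Omega$ by $\kappa_0$, and let $E$ be its algebraic closure in $\Omega$. Then $E$ embeds in $\cM$ over $\bK(G^2)$.
\end{prop}

\begin{proof}
The map $\kappa_0$ is a trivial fibration with fiber $G^4$. Hence $E/\bK(G^2)$ is finite and Galois, and its group $\Gamma$ is a quotient of
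\[
\Gal(\Omega/\bK(G^6))\subset\prod_{\omega\ne0}\Gal(L/\bK(G^2)).
\]
For a prime divisor $D\subset G^2$, the inertia groups of $\kappa_0^{-1}(D)$ map onto the inertia groups of $D$ in $\Gamma$.

Say that $D$ has \emph{type $i$} if it is the preimage of a divisor under $p_i$. A divisor has at most one type. If $\omega$ has at least two nonzero entries, then $(\kappa_0,\kappa_\omega)$ maps onto $G^2\times G^2$. If $\omega$ is the $i$-th unit vector, its image is the fiber square of $p_i$. So $\kappa_\omega(\kappa_0^{-1}(D))$ is dense, and $\kappa_\omega^*L$ is unramified along $\kappa_0^{-1}(D)$, unless $D$ has some type $i$ and $\omega$ is the $i$-th unit vector. This has two consequences:
\begin{itemize}
\item $E$ is ramified only along divisors that have a type;
\item if $I_i\subset\Gamma$ is generated by all inertia groups of divisors of type $i$, then $I_i$ and $I_j$ commute for $i\ne j$.
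\end{itemize}
We use nothing else about $E$. We may replace $G$ by an isogenous cover $\widetilde G$ and $E$ by $E\cdot\bK(\widetilde G^2)$. This preserves $\cM$, the groups $I_i$ and both properties, and we do it several times.

The extension with group $\Gamma/I_1I_2I_3$ is unramified in codimension one, and so \'etale over $G^2$ by purity of the branch locus. By (G1) we may assume $\Gamma=I_1I_2I_3$. Let $Z$ be the center of $\Gamma$ and put $P_i=I_iZ/Z$. Since the $I_i$ commute with one another, $\Gamma/Z=P_1\times P_2\times P_3$. The extension with group $P_i$ is \'etale over $p_i^{-1}(U)\cong U\times G$ for some dense open $U\subset G$. After an isogeny it is trivial on the fibers of $p_i$. It is then the pullback under $p_i$ of a homomorphism
\[
\bar\rho_i:\Gal\bigl(\overline{\bK(G)}/\bK(G)\bigr)\to P_i.
\]

Let $b_i\in H^2(\bK(G),Z)$ be the obstruction to lifting $\bar\rho_i$ to $I_iZ$. The product of the three pullbacks does lift, namely to the homomorphism $\rho$ onto $\Gamma$ that defines $E$. As the groups $I_iZ$ commute with one another, this gives
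\[
p_1^*b_1+p_2^*b_2+p_3^*b_3=0.
\]
Writing $Z$ as a product of groups of roots of unity, we may regard $b_i$ as a tuple of Brauer classes. Take residues along $p_i^{-1}(D')$ for a prime divisor $D'\subset G$. The terms with $j\ne i$ have no residue there. The $i$-th term has as residue the pullback of the residue of $b_i$ along $D'$, and this pullback is injective because $p_i^{-1}(D')\cong D'\times G$. So $b_i$ has no residues on $G$. By purity for the Brauer group \cite[Section 3.7]{CS} and the Kummer sequence, it comes from $H^2(G,Z)$. By (G2) we may assume $b_i=0$.

Choose lifts $\rho_i$ of $\bar\rho_i$. Then $\rho=\eta\cdot\prod_ip_i^*\rho_i$ for a homomorphism $\eta$ to $Z$, ramified only along divisors that have a type. Each $p_i^*\rho_i$ is trivial over $\cM$, so it remains to show the same for $\eta$. A cyclic component of $\eta$ corresponds to $\sqrt[\ell]{R}$ for some $R\in\bK(G^2)^\times$ with
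\[
\operatorname{div}R\equiv p_1^*D_1+p_2^*D_2+p_3^*D_3\pmod\ell,
\]
where the $D_i$ are divisors on $G$. The group $\operatorname{Pic}(G)/\ell$ embeds in $H^2(G,\mu_\ell)$. So after an isogeny $D_i\equiv\operatorname{div}R_i\pmod\ell$ for some $R_i\in\bK(G)^\times$. The $\ell$-th root of $R/\prod_ip_i^*R_i$ defines an \'etale cover of $G^2$, so it lies in $\cM$ by (G1). The roots of the $p_i^*R_i$ lie in $\cM$ too, and hence so does $\sqrt[\ell]{R}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group}]
\emph{Step 1: normalization.} Replace $G$ by an isogenous cover with torsion free fundamental group, lift $\gamma_1,\gamma_2$ to it, and let $\gamma_3$ be their product. The field $\cM$ is the compositum of the $\acl(x_i)$. Choose finite extensions $K_i/\bK(x_i)$, Galois over $\bF(x_i)$, such that $\gamma_i\in G(K_i)$ and $\bK(W)\cap\cM\subset K_1K_2K_3$. Apply Lemma \ref{cover} with $L=\bK(W)K_1K_2K_3$, and then saturate the $x_i$. Since $\cM$ is Galois over $\bK(G^2)$, the fields $L$ and $\cM$ are linearly disjoint over $K_1K_2K_3$. So now $\gamma_i\in G(\bK(x_i))$, and
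\begin{equation}\label{eq:disjoint}
\bK(W)\text{ and }\cM\text{ are linearly disjoint over }\bK(x_1,x_2,x_3).
\end{equation}

By Lemma \ref{stein}, the algebraic closure of $\bK(\gamma_3)$ in $\bK(x_1,x_2)$ is generated by a lift $\gamma(x_1,x_2)$ of $\gamma_3$ to an isogenous cover of $G$. This lift is defined over $\bK(x_3)$, as $x_3$ is saturated. For a general $\bK$-point $(x_1^0,x_2^0)$, uniqueness of lifts gives
\[
\gamma(x_1,x_2)=\gamma(x_1,x_2^0)\cdot\gamma(x_1^0,x_2^0)^{-1}\gamma(x_1^0,x_2).
\]
We pass to this cover of $G$ and take the two factors as the new $\gamma_1,\gamma_2$. Then
\begin{equation}\label{eq:closed}
\bK(\gamma_3)\text{ is algebraically closed in }\bK(x_1,x_2).
\end{equation}

Next we descend to $\bF$. The group $G$ and the $\gamma_i$ are defined over a finite extension $\bF'$ of $\bF$. Let $\mathcal{G}$ be the Weil restriction of $G$ from $\bF'$ to $\bF$. Each $\gamma_i$ gives a point $\gamma_i'\in\mathcal{G}(\bF(x_i))$, and $\gamma_1'\gamma_2'=\gamma_3'$. The closure $H_i$ of the image of $\gamma_i'$ is a variety of dimension $r$, and $\overline{H_1H_2}=H_3$. Translate $\gamma_1'$ on the left and $\gamma_2'$ on the right by $\bF$-points, so that $1\in H_1\cap H_2$. Then $H_1,H_2\subset H_3$. So all three coincide and form a connected subgroup $H$ over $\bF$. By \eqref{eq:closed} we have $\bK(\gamma_3')=\bK(\gamma_3)$, so the natural homomorphism $H\to G$ over $\bK$ is birational, and hence an isomorphism. We replace $G,\gamma_i$ by $H,\gamma_i'$.

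Let $X_i$ be the locus of $x_i$, shrunk so that $\gamma_i:X_i\to G$ is \'etale. Put
\[
S=\{(x_1,x_2,x_3)\in X_1\times X_2\times X_3:\gamma_1(x_1)\gamma_2(x_2)=\gamma_3(x_3)\}.
\]
It is \'etale over $G^2$, and geometrically irreducible by \eqref{eq:closed}. Shrink $W$ so that $W\to S$ is an \'etale morphism.

\emph{Step 2: removing the cover.} We claim that
\begin{equation}\label{eq:remove}
\E_Wf_1f_2f_3=\E_Sf_1f_2f_3+O(q^{-1/16}).
\end{equation}
Let $\nu(s)$ be the number of points of $W(\Fq)$ above $s\in S(\Fq)$. Up to $O(q^{-1/2})$, the difference of the two averages is
\[
\Delta=\E_{u\in G(\Fq)^3}\sum_{s\mapsto\kappa(u)}(\nu(s)-1)\prod_{i=1}^3f_i(x_i(s)).
\]
The point $x_i(s)$ ranges over a set of $O(1)$ elements that does not depend on $u_i$. For $i=1,2,3$ in turn, apply the Cauchy--Schwarz inequality. Keep outside all copies of $x_i$ and of the $u_j$ with $j\ne i$, and duplicate the remaining variables. This removes $f_i$, and we end with
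\begin{equation}\label{eq:box}
|\Delta|^8\ll\E_{u\in G(\Fq)^6}\sum_{(s_\omega)}\prod_{\omega\in\{0,1\}^3}(\nu(s_\omega)-1).
\end{equation}
Here $s_\omega\in S(\Fq)$ lies above $\kappa_\omega(u)$, and $x_i(s_\omega)$ is required not to depend on $\omega_i$.

Expand the seven factors with $\omega\ne0$, and write each $\nu(s_\omega)$ that occurs as a count of points of $W$. Up to $O(q^{-1/2})$, the right side of \eqref{eq:box} becomes a signed sum of $O(1)$ terms $\E_T(\nu(s_0)-1)$, where $T$ is a variety \'etale over $G^6$. The point $s_0$ is determined by its three neighbors in the cube. So $\bK(T)$ embeds in the field $\Omega$ of Proposition \ref{monodromy}, where $L$ is the Galois closure of $\bK(W)/\bK(G^2)$.

Embed $\bK(S)$ in $\bK(T)$ by $s_0$. By that proposition, its relative algebraic closure embeds in $\cM$ over $\bK(G^2)$. Since $\cM$ is Galois over $\bK(G^2)$, it also does so over $\bK(S)$. Now \eqref{eq:disjoint} shows that $T\times_SW$ is geometrically irreducible. Hence $\E_T\nu(s_0)=1+O(q^{-1/2})$, which proves \eqref{eq:remove}.

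\emph{Step 3: characters.} For $g\in G(\Fq)$, let $F_i(g)$ be the sum of $f_i$ over the points of $X_i(\Fq)$ above $g$. By \eqref{eq:remove}, the average $\E_{g,h}F_1(g)F_2(h)F_3(gh)$ is large. By \eqref{eq:fourier}, there is an irreducible $\rho$ such that both $\|\widehat{F_3}(\rho)\|_{\mathrm{op}}$ and $1/\dim\rho$ are large.

The closures of the sets of products of $j$ commutators are irreducible and increase with $j$, so a product of $r$ commutators gives a dominant map to $G'$. By (G3) and Lemma \ref{stein}, the product of $2r$ commutators has geometrically irreducible generic fiber over $G'$. It is therefore uniformly distributed on $G'(\Fq)$ up to $O(q^{-1/2})$. On the other hand, Schur's lemma gives
\[
\E_{g,h}\rho(ghg^{-1}h^{-1})=(\dim\rho)^{-2}I.
\]
If $\rho$ were nontrivial on the normal subgroup $G'(\Fq)$, its average over that subgroup would vanish. We would get $(\dim\rho)^{-4r}\ll q^{-1/2}$, a contradiction.

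So $\rho$ is a character of $G(\Fq)/G'(\Fq)$. It extends to a character $\chi$ of $A(\Fq)$, where $A=G/G'$. Let $\alpha:X_3\to A$ be induced by $\gamma_3$. The largeness of $\widehat{F_3}(\rho)$ says that $\E_{X_3}f_3\,\chi(\alpha)$ is large.
\end{proof}

\section{Final Arguments}\label{sec:final}

We begin with the inverse theorem, which only needs to be translated back to finite fields.

\begin{proof}[Proof of Theorem \ref{inverse}]
Take $N$ as in Section \ref{sec:convention}, and at least the exponent given by Theorem \ref{PET}. If the theorem fails for some $M$, choose a counterexample with $C=n$ for each $n$ and form the ultraproduct. Apply Theorem \ref{PET} to $a=\pi_0$, $b=\pi_I$ and $c=\pi_J$, written in affine coordinates. It gives phases of bounded size whose correlation with $f_0$ is $\gg\delta^N$. This is a contradiction for large $n$.
\end{proof}

The other results require averages of characters. Let $W$ be smooth, let $w_0\in W(\bF)$, and let $\alpha:W\to A$ be a morphism to a connected commutative group with $\alpha(w_0)=0$. Consider factorizations $\alpha=\lambda\circ\alpha'$ over $\bK$, where $\lambda:A'\to A$ is a homomorphism of connected commutative groups with finite kernel and $\alpha'(w_0)=0$. We call $\alpha$ \emph{primitive} if $\lambda$ is an isomorphism in every such factorization.

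\begin{prop}\label{character}
There is such a factorization over $\bF$ with $\alpha'$ primitive. If $\alpha$ is primitive and $\chi\ne1$, then $\E_W\chi(\alpha)\ll q^{-1/(4\dim A)}$. Consequently, for any morphism $\alpha$ from a smooth variety to $A$, the function $\chi(\alpha)$ is either constant or has average $o(1)$.
\end{prop}

\begin{proof}
Let $r=\dim A\ge1$. The closure of the $r$-fold sumset of $\alpha(W)$ is a connected subgroup $H$. Let $A'$ be the normalization of $H$ in the algebraic closure of $\bF(H)$ inside $\bF(W^{2r})$, the embedding being given by the sum map. By Lemma \ref{stein}, the map $\lambda:A'\to H$ is \'etale. As $W$ is smooth, the sum map lifts to a morphism $\Sigma:W^{2r}\to A'$, and its generic fiber is geometrically irreducible.

Take $\Sigma(w_0,\dots,w_0)$ as origin, so that $\lambda$ is an isogeny over $\bF$. Put $\alpha'(w)=\Sigma(w,w_0,\dots,w_0)$. Uniqueness of lifts gives $\Sigma=\sum_j\alpha'(w_j)$. Any factorization of $\alpha'$ gives one of $\Sigma$, so $\alpha'$ is primitive. For a nontrivial character $\chi'$ of $A'(\Fq)$,
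\[
\bigl(\E_W\chi'(\alpha')\bigr)^{2r}=\E_{W^{2r}}\chi'(\Sigma)=O(q^{-1/2}).
\]
If $\alpha$ is primitive, then $\lambda$ identifies $A'$ with $A$, and this is the stated bound. For the last assertion apply it to $\alpha-\alpha(w_0)$, with $\chi'=\chi\circ\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $k\ge1$. If the theorem fails, an ultraproduct of counterexamples gives a pattern over $\bF$ and a set $B$ of density at least a constant $\delta>0$ with $\Lambda(1_B,\dots,1_B)=o(1)$.

We give the $\bF$-points of each variety their Loeb probability measure. The integral of the ultralimit of a function is the ultralimit of its averages, and every bounded measurable function is almost everywhere such an ultralimit. A dominant morphism pushes Loeb measure forward to at most a constant multiple of Loeb measure. So the limit of $\Lambda$, which we again call $\Lambda$, is defined on bounded measurable functions.

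A product of two phases is almost everywhere a sum of phases, as one sees from the fiber product of the two covers. Hence the phases span a self-adjoint algebra, which is dense in $L^1$ of the $\sigma$-algebra $\mathcal{Z}$ they generate. Put $g=\E(1_B\mid\mathcal{Z})$. Then $1_B-g$ is orthogonal to all phases. Applying Theorem \ref{PET} at each index gives
\[
\Lambda(g,\dots,g)=\Lambda(1_B,\dots,1_B)=0.
\]
We show that the left side is positive. Since $0\le g\le1$ and $\int g>0$, there is a linear combination $\psi$ of phases such that
\[
\Phi=g^{k+1}-2k|g-\psi|
\]
has positive integral. By Lemma \ref{cover}, there is a cover $\tau:Y\to X$ with $\int_Y\Phi>0$ over which all covers occurring in $\psi$ split geometrically. Only the sheets defined over $\bF$ contribute, so almost everywhere on $Y$ we have
\[
\psi=\sum_{l=1}^mc_l\,\chi_l(\alpha_l)
\]
for rational maps $\alpha_l$ from $Y$ to connected commutative groups. We take this as the definition of $\psi$ on $Y$. Shrink $X$, $Y$ and $V$ so that $\tau$ is finite \'etale, $V$ is smooth, and $s$ and the $\alpha_l$ are morphisms.

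The tuples $(v,y_0,\dots,y_k)$ with $\tau(y_i)=\pi_i(v)$ form a finite \'etale scheme over $V$. Let $\widetilde V$ be its connected component containing the image of
\[
\tilde s(y)=\bigl(s(\tau(y)),y,\dots,y\bigr).
\]
It is smooth and has an $\bF$-point, so it is geometrically irreducible. Each map $y_i:\widetilde V\to Y$ has the section $\tilde s$. Its generic fiber is thus smooth and connected with a rational point. So its general fibers are smooth varieties, and $y_i$ is uniformly distributed.

Consider the map to a compact torus given by
\[
\Xi=\bigl(\chi_l(\alpha_l(y_i)-\alpha_l(y_0))\bigr)_{1\le i\le k,\ 1\le l\le m}.
\]
Any character of the torus, composed with $\Xi$, has the form $\chi(\alpha)$ and equals $1$ on the image of $\tilde s$. By Proposition \ref{character}, its integral over $\widetilde V$ is $0$ or $1$. The same holds for its integral over each general fiber of $y_i$, since that fiber meets the image of $\tilde s$. So almost all of the fiber integrals equal the total integral. Therefore $\Xi$ is independent of $y_i$ in the probabilistic sense, for each $i$. Also, the law of $\Xi$ has nonnegative Fourier coefficients, so it gives positive mass to every neighborhood of the identity.

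Given $\varepsilon>0$, let $w\ge0$ be a continuous function of $\Xi$ with $\int_{\widetilde V}w=1$, supported so close to the identity that $|\psi(y_i)-\psi(y_0)|\le\varepsilon$ wherever $w>0$. On that set,
\[
\prod_{i=0}^kg(y_i)\ge g(y_0)^{k+1}-\sum_{i=1}^k\bigl(|g-\psi|(y_i)+|g-\psi|(y_0)+\varepsilon\bigr).
\]
Each $y_i$ is still uniformly distributed when we weight by $w$. Hence
\[
\int_{\widetilde V}w\prod_{i=0}^kg(y_i)\ge\int_Y\Phi-k\varepsilon,
\]
which is positive for small $\varepsilon$. Since $w$ is bounded and $\widetilde V\to V$ is a cover, $\Lambda(g,\dots,g)>0$. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Assume (a) and (b), and take $d=\max(k,\dim V)$. Put $\Lambda'=\Lambda-\prod_i\E f_i$. If the formula fails with $c=1/N$, then in a suitable ultraproduct $\Lambda'(f_0,\dots,f_k)$ is large. Whenever $\Lambda'$ is large, each of its arguments is structured. Indeed, either Theorem \ref{PET} applies or every $\E f_i$ is large.

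Shrink $V$ so that each $\pi_i$ has equidimensional fibers. Then $\Lambda'=\E_{X_0}f_0\mathcal{D}$ for a bounded dual function $\mathcal{D}$. By the Cauchy--Schwarz inequality $\Lambda'(\overline{\mathcal{D}},f_1,\dots,f_k)$ is large, so $\mathcal{D}$ is structured. This means that $\Lambda'$ stays large when $f_0$ is replaced by a suitable phase. Repeating this at each index, we may assume that each $f_i$ is a phase, with data $Y_i,A_i,\alpha_i,\chi_i$.

By (b), the fiber product $\widetilde V$ of $V$ with all the $Y_i$ is a variety after shrinking. We may take it and the $Y_i$ to be smooth. Choose a base point in $\widetilde V(\bF)$ and use its images in the $Y_i$. By Proposition \ref{character} we may assume that each $\alpha_i$ is primitive, at the cost of constant factors of modulus one. We claim that
\[
\alpha=(\alpha_0,\dots,\alpha_k):\widetilde V\to A=\prod_iA_i
\]
is primitive. Granting this, Proposition \ref{character} shows that $\Lambda$ and $\prod_i\E f_i$ both equal $1$ if all $\chi_i$ are trivial, and both equal $0$ otherwise, up to $O(q^{-1/O_d(1)})$. That contradicts the largeness of $\Lambda'$.

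To prove the claim, let $\alpha$ factor through $\lambda:A'\to A$. For every $\ell\ge1$ the map $\pi_1(Y_i)\to\pi_1(A_i)/\ell$ of fundamental groups is onto, since otherwise $\alpha_i$ would lift through a nontrivial isogeny. Apply (b) to the corresponding covers of the $Y_i$. It shows that $\pi_1(\widetilde V)\to\pi_1(A)/\ell$ is onto for every $\ell$. Hence $\lambda$ is onto on fundamental groups. The commutative group $A/\lambda(A')$ is then simply connected, so it is a vector group.

If this vector group were nontrivial, a nonzero linear form on it would give a relation $\sum_iR_i=0$ on $\widetilde V$, with $R_i\in\bK(Y_i)$. Not all $R_i$ are constant, because the $\alpha_i$ are primitive. Let $\Gamma_i$ be the group of the Galois closure of $\bK(Y_i)/\bK(X_i)$. By (b), the compositum of these closures over $\bK(V)$ has group $\prod_i\Gamma_i$. The factor $\Gamma_i$ fixes every $R_j$ with $j\ne i$, so it fixes $R_i$. Thus $R_i\in\bK(X_i)$ for all $i$, contrary to (a). So $\lambda$ is an isogeny that is onto on fundamental groups, which makes it an isomorphism.

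For the converse, spread out the data that violate (a) or (b) over a finitely generated ring, and reduce at closed points of large characteristic. If (a) fails, let $f_i$ be a fixed nontrivial additive character composed with $R_i$. Then $\Lambda\to1$, while $\E f_i\to0$ for nonconstant $R_i$ by Proposition \ref{character}. If (b) fails, we may take the $L_i$ Galois, with groups $\Gamma_i$. Their compositum over $\mathbb{C}(V)$ then has a group $\Gamma$ with $|\Gamma|<\prod_i|\Gamma_i|$. Let $f_i$ be the indicator of the points that split completely in $L_i$. Then $\E f_i\to1/|\Gamma_i|$, but $\Lambda\to1/|\Gamma|$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{prog}]
We verify (a) and (b). Complexity one implies that $F_i-F_j$ is dominant for $i\ne j$. So for every prime divisor $Z\subset\mathbb{A}^D$, the prime divisor $\pi_i^{-1}(Z)$ dominates $\mathbb{A}^D$ under each $\pi_j$ with $j\ne i$.

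For (b), we may take the $L_i$ Galois, with groups $\Gamma_i$. The group of their compositum over $\mathbb{C}(V)$ is a subgroup of $\prod_i\Gamma_i$. It maps onto each factor, since the $\pi_i$ are trivial fibrations. Its inertia groups along $\pi_i^{-1}(Z)$ lie in the $i$-th factor, where they are the inertia groups of $Z$. As $Z$ varies these generate $\Gamma_i$, because $\mathbb{A}^D$ is simply connected. So the group is the full product.

For (a), a pole of $R_i$ along $Z$ could not be canceled by the other terms. Hence the $R_i$ are polynomials. If their largest degree is $\ell\ge1$, take a suitable derivative of order $\ell-1$ in $x$. We find linear forms $\lambda_i$, not all zero, such that $\sum_i\lambda_i(x+F_i(y))$ is constant. Then $\sum_i\lambda_i=0$, so $\lambda_i\ne0$ for some $i\ge1$, and $\sum_{i\ge1}\lambda_i(F_i)$ is constant. This contradicts the linear independence hypothesis.
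\end{proof}

\end{document}
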